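\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theor}{\sc Theorem}[section]
\newtheorem{utver}[theor]{\sc Proposition}
\newtheorem{sledst}[theor]{\sc Corollary}
\newtheorem{lemma}[theor]{\sc Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theor]{\sc Definition}
\newtheorem{exa}[theor]{\sc Example}
\newtheorem{rem}[theor]{\sc Remark}

\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\def\A{\mathbb A}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\R{\mathbb R}
\def\O{\mathcal O}

\title[Euclidean complete intersections]{Euclidean complete intersections: arbitrarily degenerate Bernstein--Kouchnirenko--Khovanskii}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Esterov extended the theory of Newton polytopes from generic systems of equations to systems that are nondegenerate upon cancellations. We prove that this class is universal: in characteristic zero, every irreducible variety has a dense open subset which is such a complete intersection. The required torus coordinates are obtained from the given equations by differentiation and long division.

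The proof is elementary and does not use resolution of singularities. It shows that every reduced algebraic, analytic or formal singularity in characteristic zero is resolved by one toric morphism after an explicit re-embedding. This solves a problem of Teissier in that characteristic. It also shows that every variety, in any characteristic, is birational to a generalized complete intersection in a product of projective spaces, which is smooth in characteristic zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The reach of the BKK toolkit}
Let $k$ be an algebraically closed field, $T\simeq(k^*)^N$ a torus, and $M$ the lattice of its monomials. For a weight $w\in M^*$ and a Laurent polynomial $f$, let $\deg_w f$ be the largest value of $w$ on the monomials of $f$. The {\it leading part} $f^w$ is the sum of the terms where this value is attained. We put $\deg_w0=-\infty$ and $0^w=0$. A system of equations is {\it regular} if their differentials are independent at each of its roots.

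The Bernstein--Kouchnirenko--Khovanskii (BKK) toolkit \cite{bernst,kh} studies a system through its Newton polytopes, provided that all of its leading parts are regular. Esterov found that one may first modify the equations in a way that depends on $w$.

\begin{defin}[{\cite[Definition 1.6]{eci}}]\label{defnuc}
1. A system $f_1=\cdots=f_r=0$ in $T$ is {\it cancellable} if, for each $w$, there are {\it cancellations} $\tilde f_i\in f_i+(f_1,\ldots,f_{i-1})$ such that every set $\{\tilde f_1^w=\cdots=\tilde f_i^w=0\}$ is empty or has codimension $i$.

2. It is {\it nondegenerate upon cancellations} (NUC) if, in addition, all the systems $\tilde f_1^w=\cdots=\tilde f_i^w=0$ are regular.
\end{defin}

Unlike \cite{eci}, we include $w=0$, so our NUC complete intersections are smooth.

A NUC system over $\C$ has a {\it tropicalization}: the sequence of piecewise linear functions $w\mapsto\deg_w\tilde f_i$. These functions replace the Newton polytopes, and they determine the tropical fan and the Euler characteristic of the solution set \cite{eci,schon}. The examples studied so far come from linear equations or from polynomials with generic coefficients: arrangement complements, critical loci, engineered and symmetric complete intersections (see also \cite{kks}). We ask which varieties this extended toolkit can reach if we are free to introduce new unknowns.

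\begin{exa}
The polynomial $g=(y-x)^2-x^3$ is degenerate, as one of its leading parts is $(y-x)^2$. Let us take $u=\frac12\partial g/\partial y$ as a third unknown. The system $u-y+x=g=0$ is NUC, since its second equation has the cancellation $u^2-x^3$.
\end{exa}

We shall see that differentiating and dividing in this way always succeeds.

\subsection{Every variety is NUC}

\begin{defin}\label{defeucl}
1. The {\it main variable} $y$ of a non-constant $q\in k[x_1,\ldots,x_n]$ is the last variable on which it depends. Write $q=\lc(q)y^d+q^-$, where $\lc(q)$ is free of $y$ and the {\it tail} $q^-$ has $y$-degree less than $d$. The {\it rank} of $q$ is the pair (index of $y$, $d$). Ranks are ordered lexicographically, and constants have the lowest rank.

2. If $p$ has the same main variable and $\deg_yp\leqslant\deg_yq$, then repeated division by $p$ gives
\begin{equation}\label{digits}
\lc(p)^e\,q=a_0+a_1p+a_2p^2+\cdots,\qquad \deg_ya_j<\deg_yp,
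\end{equation}
where $e\geqslant0$ is the least exponent that makes all $a_j$ polynomials. We call the $a_j$ the {\it digits of $q$ in base $p$}. For instance, $\lc(q)$ is a digit in base $y$.

3. A finite set $P$ of non-constant polynomials is {\it Euclidean} if it contains $x_1,\ldots,x_n$, and $P\cup k$ contains $q^-$, $\partial q/\partial y$ and the digits of $q$ in base $p$ for all such $p,q\in P$.
\end{defin}

A subset $S\subset P$ defines the {\it stratum} of $\A^n$ where exactly the elements of $S$ vanish:
$$X_S:=\Spec\ k[x]\bigl[q^{-1}:q\in P\setminus S\bigr]/(S).$$
Let $T_S$ be the torus with coordinates $u_q$, $q\in P\setminus S$. Put $u_q:=0$ for $q\in S$, and $u_c:=c$ for $c\in k$. Then $X_S$ is the closed subscheme of $T_S$ given by the equations
\begin{equation}\label{system}
f_q:=u_q-q(u_{x_1},\ldots,u_{x_n})=0,\qquad q\in P.
\end{equation}
Order $P$ by rank, with each variable placed first in its rank and other ties broken arbitrarily. Delete from \eqref{system} every equation that lies in the ideal of the preceding ones. We call what remains a {\it Euclidean complete intersection}.

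\begin{theor}[proved in Section \ref{smain}]\label{thmain}
1. Every finite set of non-constant polynomials is contained in a Euclidean set.

2. Every Euclidean complete intersection is cancellable.

3. It is NUC if the characteristic of $k$ is zero, or exceeds the degree of each $q\in P$ in its main variable.
\end{theor}

\begin{sledst}\label{corall}
Every irreducible variety has a dense open subset isomorphic to a cancellable complete intersection, which is NUC in characteristic zero. Hence every variety is a finite disjoint union of such complete intersections.
\end{sledst}

\begin{proof}
We may assume $X\subset\A^n$. Let $P$ contain generators of the ideal of $X$, and let $S$ consist of the elements of $P$ that vanish on $X$. Then $X_S$ is a dense open subscheme of $X$. The last statement follows by Noetherian induction.
\end{proof}

\begin{rem}\label{remmain}
1. The cancellations are given by the explicit formula \eqref{defE} below, and so is the tropicalization $m_q(w)=\deg_w\tilde f_q$. Over $\C$, \cite[Theorem 4.12]{eci} thus gives
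$$e(X_S)=\frac{\delta^N}{N!}\prod_q\frac{m_q}{1+m_q},\qquad N=|P\setminus S|.$$
Here $\delta$ is the corner locus operator, and the product runs over the retained equations. Summing over strata, we get a BKK formula for the Euler characteristic of the solution set of an arbitrary system of equations.

2. The corollary fails without cancellations. There are countably many tuples of Newton polytopes, and the nondegenerate systems for each tuple form an open subset of a vector space. Since $M_g$ is not unirational for $g\geqslant24$ \cite{eh}, a very general complex curve of such a genus is not birational to a classical nondegenerate complete intersection.

3. Tevelev \cite{tev07} conjectured that every variety has a sch\"on open subset. Luxton and Qu \cite{lq} deduced this in characteristic zero from resolution of singularities. The corollary strengthens their theorem, because NUC complete intersections are sch\"on. Their construction does not provide a complete intersection or its equations.

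4. The ingredients are classical. Closing a set of polynomials under derivatives and remainders is the idea of the decision procedures of Cohen \cite{cohen} and H\"ormander \cite[Appendix A.2]{horm}. The keys of Section \ref{smain} are modelled on MacLane's key polynomials \cite{maclane}, and the number $\rho$ used there is a version of the invariant $\epsilon$ of \cite{dms}. The new point is that one finite set serves all weights at once, and that the leading parts then form a regular system. As in the decision procedures, this set may be enormous; we make no attempt to economize.
\end{rem}

\subsection{Resolution by one toric morphism}
A closed embedding $X\subset\A^N$ is {\it torific} if $X\cap T$ is dense in $X$ and the following holds. There is a proper birational toric morphism $Z\to\A^N$, with $Z$ smooth, such that the closure of $X\cap T$ in $Z$ is smooth and transversal to the orbits.

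Teissier asked whether every reduced equidimensional algebraic or formal germ has a torific embedding (see the introduction of \cite{fgm}). Such embeddings have been constructed directly for special classes, including curves \cite{gt,fgm}, irreducible quasi-ordinary hypersurfaces \cite{gp} and splice type surfaces \cite{cps}. Tevelev \cite{tev14} showed that any embedded resolution of an irreducible projective variety is induced by a toric morphism. The problem, as Teissier states it in \cite[Section 1]{teis}, is to obtain torific embeddings without assuming resolution. We solve it in characteristic zero.

\begin{theor}[proved in Section \ref{storic}]\label{thtor}
Let $k$ have characteristic zero.

1. For an irreducible $X\subset\A^n$, there is a closed embedding $\A^n\subset\A^N$ which is torific for both $X$ and $\A^n$, with the same $Z$. Both $X\cap T$ and $\A^n\cap T$ are NUC complete intersections. A prescribed proper closed subset of $X$ can be kept out of $T$.

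2. Every reduced affine variety has a torific embedding.

3. Every reduced formal germ over $k$, and every reduced complex analytic germ, has a torific embedding in some $(\A^N,0)$.
\end{theor}

\begin{rem}
1. Together with Section \ref{smain}, this is a short self-contained proof of resolution of singularities in characteristic zero. As in the proofs of Abramovich--de Jong \cite{adj} and Bogomolov--Pantev \cite{bp}, the resolution need not be an isomorphism over the whole smooth locus.

2. The characteristic matters only in the proof that a certain derivative is non-zero. We do not obtain torific embeddings in small positive characteristic.
\end{rem}

\subsection{Generalized complete intersections}
The following notion was introduced in \cite{gcicy} as a source of Calabi--Yau manifolds, and it is one of the motivating examples of \cite{eci}. Let $A$ be a product of projective spaces. A {\it generalized complete intersection} in $A$ is the last term of a chain $A=Y_0\supset Y_1\supset\cdots\supset Y_r$ in which $Y_i$ is an effective Cartier divisor on $Y_{i-1}$, whose line bundle is restricted from $A$. The section defining $Y_i$ need not extend to $A$.

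\begin{theor}[proved in Section \ref{sgci}]\label{thgci}
Every irreducible projective variety admits a birational morphism from a generalized complete intersection in a product of projective spaces. In characteristic zero, all members of its chain can be taken smooth.
\end{theor}

\begin{rem}
In particular, every smooth projective curve in characteristic zero is itself a generalized complete intersection. In higher dimensions one cannot avoid birational modifications. By adjunction, the Chern classes of a smooth generalized complete intersection are polynomials in divisor classes. This fails for the Grassmannian $G(2,5)$, where $c_2=11\sigma_2+12\sigma_{1,1}$.
\end{rem}

\subsection{What the tropicalization does not see}
Since the class of NUC varieties is so wide, some of the hopes for it are too optimistic. In \cite[Question 1.6]{schon}, it is asked whether the components of a sch\"on complete intersection lie in distinct cosets of a subtorus. In \cite[Remark 1.18]{schon}, the Betti and Hodge--Deligne numbers of a Newtonian sch\"on complete intersection are expected to depend only on its tropicalization. Both statements fail.

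\begin{utver}[proved in Section \ref{scurves}]\label{propcurves}
There are two NUC curves in $(\C^*)^{26}$ with the same tropicalization, one connected and the other with two components. Neither of these two components lies in a coset of a proper subtorus.
\end{utver}

\subsection{Structure of the paper}
Section \ref{smain} is pure algebra and proves Theorem \ref{thmain}. Section \ref{storic} translates it into the language of toric compactifications and proves Theorem \ref{thtor}. Section \ref{sgci} passes from toric varieties to products of projective spaces. Section \ref{scurves} is independent of the rest and constructs the two curves.

\section{Euclidean complete intersections are NUC}\label{smain}

\subsection{Euclidean sets exist}\label{sexist}
We prove Theorem \ref{thmain}.1. Add the variables to the given set, and treat the ranks that occur in it from the top down. To treat a rank $r$, adjoin the non-constant polynomials among the following:

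-- the tails and derivatives of the elements of rank $r$;

-- the digits of $q$ in base $p$, for all elements $p$ of rank $r$ and all elements $q$ for which these digits are defined.

Each new polynomial has rank below $r$, so the elements of rank at least $r$ never change again. The treated ranks strictly decrease in a well ordered set, so the process stops. Each pair $(p,q)$ is taken care of at the rank of $p$, so the result is Euclidean.\hfill$\square$

\subsection{Leading parts of an ideal}
A Laurent polynomial ring is Cohen--Macaulay. Hence the condition of Definition \ref{defnuc}.1 says that each $\tilde f_i^w$ is a non-zero-divisor modulo the previous ones. (Every element of the zero ring counts as a non-zero-divisor.) We need the following standard fact about such sequences.

\begin{lemma}\label{linit}
Let $g_1,\ldots,g_r$ be non-zero, and let each $g_i^w$ be a non-zero-divisor modulo $g_1^w,\ldots,g_{i-1}^w$. Then $h^w\in(g_1^w,\ldots,g_r^w)$ for every $h\in(g_1,\ldots,g_r)$.
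\end{lemma}

\begin{proof}
For $h\ne0$, write $h=\sum h_ig_i$ with the least possible value of the integer $D=\max_i\deg_w(h_ig_i)\geqslant\deg_wh$. If $D=\deg_wh$, we are done. Otherwise the terms of degree $D$ give a homogeneous relation $\sum\eta_ig_i^w=0$. By the assumption, it is a combination of Koszul relations: $\eta_i=\sum_j\kappa_{ij}g_j^w$, where $(\kappa_{ij})$ is alternating and $\kappa_{ij}$ is homogeneous of degree $D-\deg_wg_i-\deg_wg_j$. Replacing $h_i$ with $h_i-\sum_j\kappa_{ij}g_j$ lowers $D$, a contradiction.
\end{proof}

\subsection{The cancellations}
Fix an ordered Euclidean set $P$, a subset $S$, and a weight $w$ on $T_S$. For $a\in P\cup k$, put $w(a):=\deg_wu_a$. Thus $w(a)=-\infty$ if and only if $u_a=0$. Constants are regarded as preceding all elements of $P$.

Let $\Lambda_q$ (resp.\ $\Lambda_{<q}$) be the ring of Laurent polynomials in the coordinates $u_a$ with $a\leqslant q$ (resp.\ $a<q$). Note that $f_q\in\Lambda_q$. Let $J_{<q}$ be the ideal generated by the $f_a$ with $a<q$. Since $u_a\equiv a(u_{x_1},\ldots,u_{x_n})$ modulo $J_{<q}$ for $a<q$, we have the following rule.
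\begin{equation}\label{rule}
\text{Polynomial identities between elements $a<q$ hold between the $u_a$ modulo $J_{<q}$.}
\end{equation}

\begin{defin}\label{defkey}
We define polynomials $\tilde f_q$, and call some elements of $P$ {\it keys}, by recursion on $q$.

1. A variable $q$ is a key, and $\tilde f_q:=f_q=0$.

2. Let $q$ be any other element, and let $\phi$ be the last key before it. The main variable of $q$ is a key, so it is also the main variable of $\phi$. Put $c=\lc(\phi)$, and expand $c^eq=\sum_ja_j\phi^j$ as in \eqref{digits}. Define
\begin{equation}\label{defE}
\tilde f_q:=u_q-E_q,\qquad
E_q:=\begin{cases}u_{q^-}&\text{if }u_{\lc(q)}=0,\\[2pt]
u_c^{-e}\sum_ju_{a_j}u_\phi^j&\text{otherwise.}\end{cases}
\end{equation}
We call $q$ a key if $u_{\lc(q)}\ne0$ and $w(q)<\deg_wE_q$.
\end{defin}

Every key $\phi$ has $u_{\lc(\phi)}\ne0$, so \eqref{defE} makes sense. The elements $c$ and $a_j$ have lower rank than $\phi$, so they precede it. In particular, the non-zero terms of $E_q$ are distinct monomials. Reasoning as in \eqref{rule}, we get $q(u_{x_1},\ldots,u_{x_n})\equiv E_q$, that is,
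$$\tilde f_q\equiv f_q\pmod{J_{<q}}.$$
Hence the $\tilde f_a$ with $a<q$ generate $J_{<q}$. We shall study the rings
$$R_{<q}:=\Lambda_{<q}/(\tilde f_a^w:a<q),\qquad R_q:=\Lambda_q/(\tilde f_a^w:a\leqslant q).$$

\begin{utver}\label{propci}
1. If $\tilde f_q\ne0$, then $\tilde f_q^w$ is a non-zero-divisor in $\Lambda_q/(\tilde f_a^w:a<q)$.

2. Let $\phi$ be the last key with $\phi\leqslant q$. If $\phi\notin S$, then $R_q$ is a localization of the polynomial ring $B[u_\phi]$ over some quotient $B$ of $\Lambda_{<\phi}$.
\end{utver}

A polynomial with invertible leading coefficient is a non-zero-divisor, and it remains one after localization. So part 2 has the following consequence.
\begin{equation}\label{nzd}
\begin{gathered}
\text{A non-zero polynomial in $u_\phi$ whose non-zero coefficients are}\\
\text{monomials of $\Lambda_{<\phi}$ is a non-zero-divisor in $R_q$.}
\end{gathered}
\end{equation}

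\begin{proof}
We use induction on $q$. If $q$ is a variable, then $R_q$ is $R_{<q}[u_q^{\pm1}]$ or $R_{<q}$, and both claims are clear. Otherwise, let $\phi$ be the last key before $q$, and put $m:=\deg_wE_q$ and $G:=E_q^w$.

{\bf I.} If $w(q)>m$, then $\tilde f_q^w=u_q$ is invertible, and $R_q=0$.

{\bf II.} If $w(q)=m$, then $q$ is not a key. For $m=-\infty$, we have $\tilde f_q=0$ and $R_q=R_{<q}$. For finite $m$, the polynomial $\tilde f_q^w=u_q-G$ is monic in the new variable $u_q$, so it is a non-zero-divisor. In this case $R_q=R_{<q}[1/G]$ is a further localization.

{\bf III.} If $w(q)<m$, then $\tilde f_q^w=-G$. If $G$ is a monomial, then $R_q=0$. If it is not, then $u_{\lc(q)}\ne0$ and $\phi\notin S$, and $q$ is a key. By \eqref{nzd} for the preceding element, $G$ is a non-zero-divisor in $R_{<q}$. With $B:=R_{<q}/(G)$, we have $R_q=B[u_q^{\pm1}]$ for $q\notin S$, and $R_q=B$ for $q\in S$.
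\end{proof}

By part 1 and Lemma \ref{linit}, the leading part of each element of $J_{<q}$ vanishes in $R_{<q}$.

\vspace{1ex}

{\it Proof of Theorem \ref{thmain}.2.} The retained equations that precede $f_q$ generate $J_{<q}$. So, if $f_q$ is retained, then $\tilde f_q$ is a cancellation of it, and $\tilde f_q\ne0$.

If $f_q$ is deleted, then $\tilde f_q$ lies in the ideal $J_{<q}\Lambda_q$. Its leading part then vanishes in $\Lambda_q/(\tilde f_a^w:a<q)$. By Proposition \ref{propci}.1, either $\tilde f_q=0$ or this ring is already zero. Thus the deleted equations contribute nothing to the rings $R_q$, and Proposition \ref{propci}.1 gives the condition of Definition \ref{defnuc}.1.\hfill$\square$

\subsection{Regularity}
Now assume that the characteristic is as in Theorem \ref{thmain}.3. When we consider an element $q$ with main variable $y$, a prime denotes $\partial/\partial y$. For every $a\leqslant q$, the derivative $a'$ is a constant or an element of $P$ that precedes $a$.

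\begin{utver}\label{propreg}
1. The scheme $\Spec R_q$ is smooth over $k$.

2. Assume that $R_q\ne0$, and that the last key $\phi\leqslant q$ is not in $S$. Then $\rho:=w(\phi')-w(\phi)$ is finite, and
$$w(a')\leqslant w(a)+\rho\ \text{ for }a\leqslant q,\qquad w(a')\leqslant w(a)+\rho-1\ \text{ for }a<\phi.$$
\end{utver}

\begin{proof}
We use induction on $q$, and may assume $R_q\ne0$. Then also $R_{<q}\ne0$, so no element of $J_{<q}$ has a monomial as its leading part. If $q=y$, then part 1 is clear. Part 2 holds as well, since $y'=1$ and $a'=0$ for $a<y$.

Otherwise, let $\phi$ be the last key before $q$, and keep the notation $m$ and $G$. We are in Case II of the preceding proof, or in Case III with $G$ not a monomial. In Case II, part 1 is clear, because $R_q$ is a localization of $R_{<q}$. If $\phi\in S$, then we are in Case II and part 2 is vacuous. So assume $\phi\notin S$, and let $\rho$ be the number attached to $\phi$.

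{\bf A.} {\it Suppose $u_{\lc(q)}=0$.} We are in Case II, so $w(q)=w(q^-)$. Apply \eqref{rule} to the identity $q'=d\lc(q)y^{d-1}+(q^-)'$. It gives $u_{q'}-u_{(q^-)'}\in J_{<q}$. This difference cannot have a monomial leading part, so $w(q')=w((q^-)')$. By induction, this is at most $w(q^-)+\rho=w(q)+\rho$, which proves part 2.

{\bf B.} {\it From now on, suppose $u_{\lc(q)}\ne0$. We claim that $w(q')\leqslant m+\rho$.} Differentiating $c^eq=\sum a_j\phi^j$ and applying \eqref{rule}, we see that $J_{<q}$ contains
$$h:=u_{q'}\ -\ u_{\phi'}\,u_c^{-e}\sum\nolimits_jj\,u_{a_j}u_\phi^{j-1}\ -\ u_c^{-e}\sum\nolimits_ju_{a_j'}u_\phi^j.$$
The second summand has degree at most $m+\rho$. The third has degree at most $m+\rho-1$, by the inductive hypothesis for the digits $a_j<\phi$. If $w(q')>m+\rho$, then $h^w=u_{q'}$ is a monomial, which is impossible. This proves the claim, including the case $m=-\infty$. In Case II we have $m=w(q)$, so the proof is complete.

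{\bf C.} {\it It remains to treat Case III.} Here $m$ is finite, and $\deg_wh\leqslant m+\rho$. The homogeneous component of $h$ of degree $m+\rho$ is either $0$ or $h^w$, so it vanishes in $R_{<q}$. This means that
\begin{equation}\label{jac}
u_{\phi'}\,\frac{\partial G}{\partial u_\phi}=\begin{cases}u_{q'}&\text{if }w(q')=m+\rho,\\0&\text{otherwise,}\end{cases}\qquad\text{in }R_{<q}.
\end{equation}
The polynomial $G$ has at least two terms, and its degree in $u_\phi$ is at most $\deg_yq$. By the assumption on the characteristic, $\partial G/\partial u_\phi$ is a non-zero polynomial. By \eqref{nzd}, it is a non-zero-divisor in the non-zero ring $R_{<q}$. As $u_{\phi'}$ is invertible, this excludes the second line of \eqref{jac}. We conclude that
$$w(q')=m+\rho,\qquad\text{and}\qquad\partial G/\partial u_\phi\ \text{ is invertible in }R_{<q}.$$

By Proposition \ref{propci}.2, $\partial/\partial u_\phi$ acts on the smooth algebra $R_{<q}$ as a derivation. Hence $dG$ vanishes nowhere on $\Spec R_{<q}$. So $R_{<q}/(G)$ is smooth, and therefore so is $R_q$.

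Finally, $q$ is the new last key. If $q\notin S$, then $w(q)\leqslant m-1$ is finite, so the new value $w(q')-w(q)$ of $\rho$ is finite and at least $\rho+1$. The inequalities $w(a')\leqslant w(a)+\rho$ for $a<q$ now give part 2.
\end{proof}

{\it Proof of Theorem \ref{thmain}.3.} The leading parts of the first $i$ cancelled equations define the product of some $\Spec R_q$ with a torus. This scheme is smooth, and it is empty or has pure codimension $i$. So the differentials of these $i$ leading parts are independent at each of its points.\hfill$\square$

\section{Toric compactifications}\label{storic}

\subsection{Adapted fans}
For a smooth complete fan $\Sigma$ in $M^*\otimes\R$, let $X_\Sigma\supset T$ be its toric variety, and let $O_\sigma$ be the orbit of a cone $\sigma$. Since degrees are maxima, we use the convention that a monomial $u^b$ is regular along $O_\sigma$ if $w(b)\leqslant0$ for all $w\in\sigma$.

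Consider a cancellable system whose cancellations for all $w$ are drawn from one finite list of non-zero polynomials. Euclidean complete intersections have this property, by \eqref{defE}. We call $\Sigma$ {\it adapted} if, for any two monomials $u^a$ and $u^b$ of a polynomial in the list, the function $w\mapsto w(a-b)$ does not change sign on any cone.

Adapted fans exist by the following lemma of De Concini and Procesi \cite{dcp}, whose proof we recall. To {\it bisect} a two-dimensional cone with primitive generators $v_1,v_2$ means to perform the star subdivision at $v_1+v_2$. This blows up the intersection of two toric divisors.

\begin{lemma}\label{lfan}
Given finitely many elements of $M$, a smooth complete fan can be refined by bisections so that none of them changes sign on any cone.
\end{lemma}

\begin{proof}
It suffices to treat one element $b$, which we regard as a function on $M^*$. Call a two-dimensional cone {\it bad} if its generators satisfy $b(v_1)>0>b(v_2)$, and call $b(v_1)-b(v_2)$ its height. Bisect a bad cone of the maximal height $h$, and put $v=v_1+v_2$.

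Let $v$ and $v_3$ span a new bad cone, say with $b(v)>0>b(v_3)$. Then $v_1$ and $v_3$ spanned a bad cone before, so $b(v)-b(v_3)<b(v_1)-b(v_3)\leqslant h$. The case $b(v)<0$ is symmetric. So the number of bad cones of height $h$ drops, and eventually no bad cones remain.
\end{proof}

Over $\C$, the next statement is close to \cite[Theorem 6.1]{eci}. We give a proof that works over any $k$.

\begin{utver}\label{propclosure}
Let $\Sigma$ be adapted to the system $f_1=\cdots=f_r=0$, and let $\bar H_i\subset X_\Sigma$ be the scheme-theoretic closure of $\{f_1=\cdots=f_i=0\}$.

1. $\bar H_i$ is an effective Cartier divisor on $\bar H_{i-1}$, and its line bundle is restricted from $X_\Sigma$.

2. If the system is NUC, then each $\bar H_i$ is smooth and transversal to the orbits.
\end{utver}

\begin{proof}
{\bf I.} For each cone $\sigma$, choose a weight $w$ in its relative interior, the corresponding cancellations $\tilde f_i$, and a monomial $u^{b_i(\sigma)}$ of $\tilde f_i^w$. Since $\Sigma$ is adapted, the function $F_i:=\tilde f_i/u^{b_i(\sigma)}$ is regular along $O_\sigma$, and it restricts to $\tilde f_i^w/u^{b_i(\sigma)}$ there.

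Let $z\in O_\sigma$. If one of $F_1,\ldots,F_i$ does not vanish at $z$, then $z\notin\bar H_i$. Otherwise, let $t_1,\ldots,t_s$ be local equations of the toric divisors through $z$. The projection $T\to O_\sigma$ is a trivial torus bundle. So cancellability implies that $t_1,\ldots,t_s,F_1,\ldots,F_i$ is a regular sequence in the local ring at $z$.

A regular sequence in a local ring can be permuted. Hence $t_1\cdots t_s$ is a non-zero-divisor modulo $(F_1,\ldots,F_i)$. On $T$, this ideal equals $(f_1,\ldots,f_i)$, so near $z$ it is the ideal of $\bar H_i$. This shows that $\bar H_i$ is a Cartier divisor on $\bar H_{i-1}$, with local equation $F_i=f_i/u^{b_i(\sigma)}$. If the system is NUC, the differentials of $t_1,\ldots,t_s,F_1,\ldots,F_i$ are independent at $z$, which proves part 2.

{\bf II.} For the primitive generator $v$ of a ray $\tau$, let $D_v$ be the toric divisor, and put $\mu(v):=v(b_i(\tau))$. Let $z\in\bar H_{i-1}\cap O_\sigma$, and let $\tau$ be a ray of $\sigma$. The $t_j$ form a regular sequence on $\bar H_{i-1}$ at $z$, so every neighbourhood of $z$ contains a point $z'\in\bar H_{i-1}\cap O_\tau$.

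Both $f_i/u^{b_i(\sigma)}$ and $f_i/u^{b_i(\tau)}$ are local equations of $\bar H_i$ at $z'$. So their ratio is a unit on $\bar H_{i-1}$ at $z'$. This ratio is a monomial, so its order along $D_v$ is zero, that is, $v(b_i(\sigma))=\mu(v)$. Therefore $\bar H_i$ is the sum of the divisor of $f_i$ and the restriction of $\sum_v\mu(v)D_v$.
\end{proof}

Let $T$ be the torus of $\A^N$, and obtain an adapted fan $\Sigma$ by bisections from the fan of $(\P^1)^N$. The preimage $Z\subset X_\Sigma$ of $\A^N$ then maps to $\A^N$ by a proper birational toric morphism. So an embedding is torific as soon as $X\cap T$ is dense in $X$ and is NUC with a finite list of cancellations.

\subsection{Irreducible varieties}
We prove Theorem \ref{thtor}.1. Let $h$ be a polynomial that vanishes on the prescribed closed subset but not on $X$. If $X=\A^n$, take a Euclidean set $P$ with $h\in P\cup k$, and $S=\varnothing$.

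Now let $d:=\dim X<n$. After a generic affine change of coordinates, the following holds on $X$: no coordinate vanishes identically, $x_1,\ldots,x_d$ are algebraically independent, and $x_1,\ldots,x_{d+1}$ generate the function field. Let $g\in k[x_1,\ldots,x_{d+1}]$ be the irreducible polynomial that vanishes on $X$. On $X$ we can write
$$h=b_0/c_0,\qquad x_j=b_j/c_j\quad(j>d+1),$$
where $b_j$ and $c_j$ are non-zero polynomials of lower rank than $g$.

Apply Section \ref{sexist} to $g$ and the non-constant $b_j,c_j$, in $d+1$ variables. Apart from $g$ and the variables, all elements of the resulting set $P$ have lower rank than $g$. So we may take $g$ to be the last element, and it is the only one that vanishes on $X$.

Embed $\A^n$ by the polynomials of $P\setminus\{g\}$ together with $x_{d+2},\ldots,x_n$. In the Euclidean complete intersection for $S=\{g\}$, the last equation is $g=0$, and the preceding ones define $\A^n\cap T$. Append to it the equations $x_j-u_{b_j}/u_{c_j}=0$ for $j>d+1$. Each of these binomials is linear in a new variable, and its leading part is either a monomial or the binomial itself. So the system remains NUC.

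This system defines a smooth irreducible variety of dimension $d$ that contains $X\cap T$, and hence equals it. On this variety $h=b_0/c_0$ does not vanish. Proposition \ref{propclosure} applies to $\A^n\cap T$ and $X\cap T$ with the same fan.\hfill$\square$

\subsection{Reducible varieties}\label{sred}
We prove Theorem \ref{thtor}.2. Let $X_1,\ldots,X_s$ be the components of $X\subset\A^n$. We may assume that no coordinate vanishes identically on any of them. Choose a polynomial $\theta_i$ that vanishes on all components except $X_i$, and is not identically zero on $X_i$. Choose distinct $\lambda_i\in k^*$, and put
$$\theta:=\sum\theta_i,\qquad\eta:=\sum\lambda_i\theta_i.$$

Let $P$ be a Euclidean set that contains generators of the ideals of all $X_i$, with $\theta\in P\cup k$. Let $S_i\subset P$ consist of the elements that vanish on $X_i$. Embed $X$ by the functions
$$x_1,\ldots,x_n,\qquad\theta,\qquad\eta,\qquad h_{i,q}:=\theta+(q-1)\theta_i\quad(1\leqslant i\leqslant s,\ q\in P\setminus S_i).$$
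On $X_i$ we have $\eta=\lambda_i\theta$, $h_{i,q}=q\theta$, and $h_{j,q}=\theta$ for $j\ne i$. Thus $X_i\cap T$ is the image of $X_{S_i}$ under a monomial map $T_{S_i}\to T$. This map has a monomial left inverse, given by $u_{x_j}=x_j$ and $u_q=h_{i,q}/\theta$ for the other $q$.

Accordingly, $T\simeq T_{S_i}\times T'$, and $X_i\cap T$ is the product of $X_{S_i}$ and a point of $T'$. It is given by a Euclidean complete intersection followed by equations $z_j=\mathrm{const}$ in the coordinates of $T'$. This system is NUC.

By Lemma \ref{lfan}, we can choose a fan adapted to all $s$ systems, such that the monomial $\eta/\theta$ extends to a morphism $X_\Sigma\to\P^1$. The closures of the $X_i\cap T$ are then smooth and transversal to the orbits. They are disjoint, because they lie over the distinct points $\lambda_i$.\hfill$\square$

\subsection{Germs}
We prove Theorem \ref{thtor}.3, for germs of positive dimension. Let $\O_i$ be the ring of formal (or convergent) power series in $x_1,\ldots,x_i$. We repeat the argument, treating invertible series as we treated non-zero constants. The changes are as follows.

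{\bf I.} {\it Euclidean sets.} Now $P=P_1\cup\cdots\cup P_n$, where $P_i\subset\O_{i-1}[x_i]$ consists of polynomials of positive degree and contains $x_i$. We require that every tail, derivative and digit $a$ formed from elements of $P_i$ is zero, or belongs to $P_i$, or has the form
$$a=\epsilon b,\qquad\epsilon\in\O_{i-1}^*,\quad b\in P_1\cup\cdots\cup P_{i-1}\cup\{1\}.$$
In the last case we fix such a presentation, with $\epsilon=1$ if $a\in P$, and put $u_a:=\epsilon(u_{x_1},\ldots,u_{x_{i-1}})\,u_b$.

Such a set can be chosen to contain any finitely many non-zero non-units of $\O_n$, up to unit factors. Indeed, after a generic linear change of $x_1,\ldots,x_n$, Weierstrass preparation turns them into elements of $\O_{n-1}[x_n]$. The process of Section \ref{sexist}, run over the ring $\O_{n-1}$, produces $P_n$ and finitely many elements of $\O_{n-1}$. We treat the non-zero non-units among these in the same way, changing only $x_1,\ldots,x_{n-1}$, and so on. As the changes are generic, no coordinate vanishes on a component of the given germ.

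{\bf II.} {\it Leading parts.} In the rings $\Lambda_q$, we allow power series in the variables $u_{x_j}$ as coefficients. We consider only the weights with $w(x_j)<0$ for all $j$. Then non-zero elements have finite degree, and their leading parts are Laurent polynomials. The leading part of an invertible power series is a non-zero constant. The rings $R_q$ are defined, as before, as quotients of Laurent polynomial rings.

The rule \eqref{rule} still holds, and each $u_a$ is either zero or has a monomial leading part. Nothing else about the $u_a$ was used in Propositions \ref{propci} and \ref{propreg}, so their proofs are unchanged. So is the proof of Lemma \ref{linit}.

{\bf III.} {\it The toric morphism.} Embed the germ as in Section \ref{sred}, after multiplying all $\theta_i$ by one unit so that $\theta\in P\cup\{1\}$. Let $o\in\A^N$ be the image of the origin. Each cancellation is a finite sum of distinct monomials with invertible power series as coefficients. We adapt the fan to these monomials.

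If a point $z\in O_\sigma$ lies over $o$, then all $x_j$ vanish on $O_\sigma$. So $w(x_j)<0$ in the relative interior of $\sigma$, and the coefficients restrict to constants on $O_\sigma$. Step I of the proof of Proposition \ref{propclosure} now applies at $z$. It shows that the strict transform is smooth and transversal to the orbits along the fibre over $o$.

Finally, forget the coordinates that do not vanish at $o$. Near $o$, the toric morphism is the product of a toric modification of the space of the remaining coordinates with the torus of the forgotten ones. On $X$, the forgotten coordinates are series in $x_1,\ldots,x_n$. So the strict transform projects isomorphically to the first factor, with the same intersections with the toric divisors. This gives a torific embedding centred at the origin.\hfill$\square$

\section{Generalized complete intersections}\label{sgci}

Proposition \ref{propclosure} provides a chain of divisors in a toric variety. We now extend this chain upwards to a product of projective spaces.

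\begin{defin}
1. A line bundle is {\it flagged} if it is the first member of a complete flag of subbundles in a trivial vector bundle.

2. A smooth projective variety $Y$ is {\it convenient} if $\Pic Y$ is generated by flagged bundles, and $Y$ is a generalized complete intersection in a product of projective spaces $A$, with a smooth chain and with $\Pic A\to\Pic Y$ surjective.
\end{defin}

For instance, $(\P^1)^N$ is convenient. The tensor product of two flagged bundles is flagged: refine the tensor product of the two flags lexicographically. So every line bundle on a convenient variety has the form $L_1\otimes L_2^{-1}$ with $L_1$ and $L_2$ flagged.

\begin{lemma}\label{lblow}
Let $Y$ be convenient, and let $D_1,D_2\subset Y$ be smooth divisors with a transversal connected intersection. Then the blow-up $Y'$ of $D_1\cap D_2$ is convenient.
\end{lemma}

\begin{proof}
Write $\O(D_1-D_2)=L_1\otimes L_2^{-1}$ with flagged $L_1$ and $L_2$. Combining their flags, we get subbundles
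$$L_1\oplus L_2=G_2\subset G_3\subset\cdots\subset G_m=\O_Y^m,\qquad\operatorname{rk}G_j=j.$$
Let $\P(G_j)$ be the bundle of lines in $G_j$, and let $s_1,s_2$ be the canonical sections of $\O(D_1),\O(D_2)$. The blow-up $Y'$ is the divisor in $\P(\O(D_1)\oplus\O(D_2))\simeq\P(G_2)$ formed by the lines that contain $(s_1,s_2)$. So we have a chain of smooth divisors
$$Y\times\P^{m-1}=\P(G_m)\supset\cdots\supset\P(G_2)\supset Y'.$$
Each $\Pic\P(G_j)$ is generated by $\Pic Y$ and the tautological bundle $\O(-1)$. Hence the line bundles of all these divisors come from $A\times\P^{m-1}$. We place this chain after the product of the chain of $Y$ with $\P^{m-1}$.

On $Y'$, the bundle $\O(-1)$ differs from the bundle of the exceptional divisor by a pull-back from $Y$. Together with $\Pic Y$, it therefore generates $\Pic Y'$. It is flagged, by $\O(-1)\subset G_2\subset\cdots\subset G_m$.
\end{proof}

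{\it Proof of Theorem \ref{thgci}.} Let $X\subset\P^n$ meet the chart $\A^n$, and let $X_S\subset X\cap\A^n$ be the dense Euclidean complete intersection of Corollary \ref{corall}. Starting from the fan of $(\P^1)^N\supset T_S$, use Lemma \ref{lfan} to reach an adapted fan $\Sigma$. We may also arrange that $(1:u_{x_1}:\cdots:u_{x_n})$ extends to a morphism $X_\Sigma\to\P^n$.

By Lemma \ref{lblow}, $X_\Sigma$ is convenient. By Proposition \ref{propclosure}, its chain continues through the $\bar H_i$ down to the closure of $X_S$, and all members are smooth in characteristic zero. This closure is integral, and it maps birationally onto $X$.\hfill$\square$

\section{Two curves with one tropicalization}\label{scurves}

We prove Proposition \ref{propcurves}. Let $Y$ be the blow-up of $\P^2_\C$ at nine distinct points $p_1,\ldots,p_9$ of a smooth cubic $E$. We consider two cases:

(a) the points are the base points of a general pencil of cubics;

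(b) the bundle $\O_E(3)(-\sum p_i)$ has order exactly two.

In both cases $|-2K_Y|$ is free of base points. Its general member $C$ is smooth and transversal to the exceptional curves. In case (a), $C$ is a disjoint union of two fibres of the cubic pencil. In case (b), it is a connected fibre of a Halphen pencil of index two (see \cite[Section 2]{cd}). In both cases $C$ is the strict transform of a sextic $\{g=0\}$ with a double point at each $p_i$.

Draw three general lines through each $p_i$. Let $D\subset Y$ be the union of the strict transforms of these $27$ lines and the nine exceptional curves. It has normal crossings, and $C$ meets it transversally, away from its nodes.

Take three lines through $p_1,p_2,p_3$ respectively as the coordinate triangle. Then $H:=Y\setminus D$ is the subvariety of $(\C^*)^{26}$ given by $24$ linear equations $u_j=\ell_j(x,y)$. This system is NUC, and its tropicalization depends only on the incidences of the lines \cite[Example 1.7(4) and Proposition 4.14]{eci}. These incidences are the same in both cases. We append the equation $g(x,y)=0$.

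For a sufficiently fine smooth fan, the closure of $H$ is obtained from $Y$ by repeatedly blowing up nodes of the boundary. Distinct boundary curves correspond to distinct rays of the fan (see \cite[Section 4]{tev07}). The curve $C$ stays smooth and transversal to the boundary. So the extended system is sch\"on and Newtonian, hence NUC by \cite[Theorem 6.1]{eci}. The tropicalization of its last equation is given by the orders of $g$ along the boundary curves. These orders depend only on the degree of the sextic and its multiplicities at the $p_i$, so they agree in the two cases.

The curve $C\cap H$ has two components in case (a), and one in case (b). Let $C_1$ be a component of $C$ in case (a). It meets the strict transform of each of the $27$ lines at a point lying on no other component of $D$. A non-trivial monomial has a zero or a pole along one of these lines, so it is not constant on $C_1\cap H$. Hence $C_1\cap H$ lies in no coset of a proper subtorus.\hfill$\square$

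\end{document}
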